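\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[textwidth=14cm,hcentering]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\lra}{\longrightarrow}

\title{Liftable varieties and de Rham spectral sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

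\begin{document}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p>0$. We determine, in every dimension, which differentials of the conjugate spectral sequence can be non-zero on a smooth projective variety that lifts to the Witt vectors of $k$. They are exactly those allowed by Drinfeld's $\ZZ/p$-grading. We also show that the Hodge-to-de Rham spectral sequence of such a variety can have a non-zero differential on any prescribed page.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The de Rham cohomology of a smooth projective variety $X$ in characteristic $p$ carries two filtrations. Each gives a spectral sequence that starts, up to Frobenius twist, from the Hodge groups $H^j(X,\Omega^i)$. Say that this group occupies the \textit{spot} $(i,j)$. In the Hodge-to-de Rham spectral sequence the differentials are
\[d_r:(i,j)\lra (i+r,\,j-r+1),\qquad r\geq 1,\]
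and in the conjugate spectral sequence they are
\[d_r:(i,j)\lra (i-r+1,\,j+r),\qquad r\geq 2.\]
It has been known since Mumford \cite{Mum} that these need not vanish. Deligne and Illusie \cite{DI} proved that they do vanish if $X$ lifts modulo $p^2$ and $\dim X\leq p$, and asked what happens in higher dimension.
\medskip

Call $X$ \textit{liftable} if it is the special fibre of a smooth projective scheme over the Witt vectors. In this paper we study which differentials can be non-zero on a liftable variety. In particular, does liftability force degeneration at some page that depends only on $p$?
\medskip

One general restriction is known in all dimensions. Drinfeld discovered that a lifting gives a $\ZZ/p$-grading of the de Rham complex (see \cite{BL}, \cite{LM}, and \cite{AS} for an earlier partial result). It follows that a conjugate differential $d_r$ vanishes unless $r\equiv 1\pmod p$. In the other direction, Petrov \cite{Pet} answered the question of Deligne and Illusie by constructing a liftable variety of dimension $p+1$ on which the first permitted differential
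\[d_{p+1}:H^0(\Omega^p)\lra H^{p+1}(\Oo)\]
is non-zero. His proof rests on a formula for the extension class of the de Rham complex in degree $p$, and he notes that it is unclear how to extend it to higher degrees. A count of dimensions shows that the Hodge-to-de Rham spectral sequence of his example does not degenerate either.

Petrov also asked whether every page of the Hodge-to-de Rham spectral sequence can carry a non-zero differential. Cheng \cite{Che} recently proved this for general varieties in characteristic $p$, using analogues of the nilmanifolds of Bigalke and Rollenske \cite{BR}. That construction does not provide liftings, and by \cite{DI} the examples with a differential starting in total degree less than $p$ have none. We have found no liftable variety in the literature with a non-zero differential beyond page $p+1$, in either spectral sequence.
\medskip

Our results are collected in the following table.

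\begin{table}[h]\caption{Non-zero differentials on liftable varieties}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{llll}
&spectral sequence&pages&spots of the source\\
\hline
Theorem \ref{conjugate}&conjugate, dimension $n$&exactly $r=mp+1$&exactly $r-1\leq i\leq n$, $j\leq n-r$\\
Theorem \ref{hodge}&Hodge-to-de Rham&every $r\geq 1$&at least all $(i,j)$ with $j\geq rp$
\end{tabular}
\end{table}

The first row is a complete answer. A conjugate differential is non-zero on some liftable $n$-fold if and only if Drinfeld's grading permits it and its source and target lie in the square $[0,n]^2$. The essential case is the differential
\[d_{mp+1}:H^0(\Omega^{mp})\dashrightarrow H^{mp+1}(\Oo)\]
in dimension $mp+1$, of which Petrov's theorem is the case $m=1$. The second row answers Petrov's question within the class of liftable varieties. There we determine the possible pages, but not all the possible spots.
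\medskip

We phrase the method in language from the homotopy theory of filtered complexes of Cirici, Egas Santander, Livernet and Whitehouse \cite{CESLW}. They represent the $r$-cycles of a filtered complex by a two-term complex $\Zz_r$, and they treat a cycle together with a witness of its survival. Over a field, a non-zero differential of length $r$ amounts to a retract isomorphic to $\Zz_r$. Products of varieties cannot lengthen it, since $\Zz_r\otimes\Zz_r$ is a sum of two complexes of the same length $r$. However, $\Zz_r$ is the cone of a map that lowers the filtration by $r$, and the $m$-th tensor power of that map lowers it by $mr$. So we take the tensor power first and the cone afterwards. We realize the map by an element of the group algebra of a finite group acting on a stack, and the cone by passing to a quotient. The main difficulty is to suppress the shorter differentials in the quotient. We do so with an explicit witness, given by the last coordinate of a sum of $m$ Witt vectors.

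The geometric input owes much to \cite{Pet}. From that paper we take the use of the $p$-torsion of a supersingular elliptic curve, and the roles of the Witt vector Bockstein and of the Frobenius twist. We do not use its theorems. The passage from stacks to projective varieties is the Godeaux--Serre construction, in the form given in \cite{BMS} and \cite{ABM}.
\medskip

Section~\ref{sec:prelim} recalls what we need about filtered complexes and about de Rham cohomology of stacks. Section~\ref{sec:length} shows how to obtain long differentials from a piece of data that we call a seed. Section~\ref{sec:seed} constructs seeds, and Section~\ref{sec:main} proves the main theorems.

\subsection*{Notation}
We fix an algebraically closed field $k$ of characteristic $p>0$ and write $W=W(k)$. Varieties are smooth, projective and connected. Filtrations are increasing and exhaustive. We use the word \textit{level} for a filtration index and \textit{weight} for a character of a torus.

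\section{Preliminaries}\label{sec:prelim}

This section fixes our conventions for spectral sequences and states the geometric results that we quote.

\subsection{Cycles and witnesses}
Let $A$ be a filtered cochain complex of $k$-vector spaces. For $a\leq b\leq\infty$ put
\[A_{[a,b]}:=F_bA/F_{a-1}A,\qquad \gr_sA:=A_{[s,s]}.\]
We index the spectral sequence by level and total degree, so that $E_1^{s,n}=H^n(\gr_sA)$ and $\delta_r:E_r^{s,n}\to E_r^{s-r,n+1}$. Write $k^n_{(s)}$ for $k$ placed in degree $n$ and pure of level $s$.

\begin{defi}[{\cite[\S3.1]{CESLW}}]
For $r\geq1$ let
\[\Zz_r(s,n):=\left(k^n_{(s)}\xrightarrow{\ 1\ }k^{n+1}_{(s-r)}\right).\]
\end{defi}

A morphism $\Zz_r(s,n)\to A$ is the same as an \textit{$r$-cycle}, that is, an element $a\in F_sA^n$ with $da\in F_{s-r}A$. The $r$-cycles represent the classes in $H^n(A_{[s-r+1,s]})$. Adapting the terminology of \cite[\S4.1]{CESLW}, we call such a class an \textit{$r$-witness} of its image in $H^n(\gr_sA)$.

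\begin{lem}\label{retract}
For $r\geq 1$ the following are equivalent.
\begin{enumerate}
\item The differential $\delta_r$ is non-zero on $E_r^{s,n}$.
\item Some class in $H^n(\gr_sA)$ has an $r$-witness but no $(r+1)$-witness.
\item The filtered complex $\Zz_r(s,n)$ is a retract of $A$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $a$ be an $r$-cycle and put $N=F_{s-r-1}A^{n+1}+d(F_{s-1}A^n)$. If $da=y+dz$ with $y\in F_{s-r-1}A$ and $z\in F_{s-1}A$, then $dy=0$ and $dz\in F_{s-r}A$. Hence $\delta_r[a]=0$ if and only if $da\in N$. This is also the condition for the class of $a$ in $H^n(\gr_sA)$ to have an $(r+1)$-witness, so (1) and (2) are equivalent.

If $da\notin N$, choose a linear form $\alpha$ on $A^{n+1}$ with $\alpha(N)=0$ and $\alpha(da)=1$. Then $(\alpha d,\alpha)$ is a morphism $A\to\Zz_r(s,n)$, left inverse to the morphism given by $a$. Finally (3) implies (1) by functoriality.
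\end{proof}

\begin{rmk}\label{dual}
Dually, morphisms $A\to k^n_{(a)}$ up to filtered homotopy are the linear forms on $H^n(A_{[a,\infty]})$. This space is invariant under filtered quasi-isomorphisms, so the same description holds in the filtered derived category. For $r\geq 1$ the identity of $k$ is a morphism
\[\iota_r:k^n_{(s)}\lra k^n_{(s-r)},\]
whose cone is $\Zz_r(s,n)$ up to a shift of degree.
\end{rmk}

\subsection{De Rham complexes of stacks}
Our stacks are quotients of varieties by finite group schemes, and hence are smooth. The de Rham cohomology of such a stack $\Xx$ and its two filtrations are defined by descent (see \cite[\S2]{ABM}). We obtain two objects $A^h(\Xx)$ and $A^c(\Xx)$ of the filtered derived category. Here $F_{-i}A^h$ is the $i$-th step of the Hodge filtration, $F_iA^c$ is the $i$-th step of the conjugate filtration, and
\[H^n(\gr_{-i}A^h)=H^{n-i}(\Xx,\Lambda^i\mathbb L_\Xx),\qquad H^n(\gr_{i}A^c)=H^{n-i}(\Xx,\Lambda^i\mathbb L_\Xx)^{(1)},\]
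where $\mathbb L_\Xx$ is the cotangent complex and $(1)$ is the Frobenius twist. In particular
\[H^n(F_0A^h)=H^n(F_nA^c)=H^n_{\dR}(\Xx),\qquad F_{-1}A^c=0.\]
For $A^h$ the differential $\delta_r$ is the Hodge-to-de Rham differential $d_r$. For $A^c$ it is the conjugate differential $d_{r+1}$, the change of index being Deligne's d\'ecalage \cite{Del}.

Both filtered complexes are multiplicative and satisfy the K\"unneth formula and the projective bundle formula. If a finite group acts on $\Xx$, then the cohomology of each subquotient $A_{[a,b]}$ has a Hochschild--Serre spectral sequence.

\begin{teo}[Drinfeld; see \cite{BL}, \cite{LM}]\label{drinfeld}
Let $X$ be a variety that lifts to $W_2(k)$. In the derived category of the Frobenius twist of $X$, the de Rham complex is a direct sum of complexes $C_a$, for $a\in\ZZ/p$, where $C_a$ has cohomology sheaves only in degrees congruent to $a$.
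\end{teo}

\subsection{Approximation by varieties}

\begin{teo}[{\cite[\S2.2]{BMS}, \cite[\S5]{ABM}}]\label{approx}
Let $\GG$ be a finite flat group scheme over $W$ and let $d\geq1$. There are a finite free representation $M$ of $\GG$, a liftable variety $Y$ of dimension $d$, and a morphism $Y\to[\PP(M_k)/\GG_k]$ whose effect on Hodge cohomology is bijective in total degree less than $d$ and injective in total degree $d$.
\end{teo}

We recall the construction, which is also the one used in \cite{Pet}. Take for $M$ a sum of enough copies of the regular representation that the non-free locus of $\PP(M)$ has codimension greater than $d$ in each fibre. By Bertini's theorem, the projective scheme $\PP(M)/\GG$ contains a complete intersection that avoids this locus and is smooth of relative dimension $d$ over $W$. Its special fibre is $Y$. The preimage of $Y$ is a complete intersection in $\PP(M_k)$. The statement on cohomology is the weak Lefschetz theorem of \cite[\S5]{ABM} for this preimage, together with its stability under quotients.

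\begin{cor}\label{transfer}
In Theorem \ref{approx} take $d=n+1$, and let $A$ be $A^h$ or $A^c$. If $\delta_r$ is non-zero on $E_r^{s,n}$ for $A(B\GG_k)$, then the same holds for $A(Y)$.
\end{cor}
\begin{proof}
By the projective bundle formula, $A(B\GG_k)$ is a retract of $A([\PP(M_k)/\GG_k])$. The graded pieces of the cone of the map from the latter to $A(Y)$ have no cohomology in degrees at most $n$. So this map is bijective on $H^n(A_{[a,b]})$ for all finite $a\leq b$. Now use condition (2) of Lemma \ref{retract}.
\end{proof}

\section{Lengthening differentials}\label{sec:length}

Here we define seeds and show that a seed of length $r$ produces differentials of length $mr$. For this section and the next, fix an integer $e\geq0$ and an even power $q$ of $p$ with $q\geq p^{e+2}$. We regard $\FF_q$ as a subfield of $k$.

\subsection{Translations of Witt polynomials}
Let $U$ be the additive group of Witt vectors of length $e+1$ over $\FF_q$, with coordinates $x_0,\dots,x_e$. Write $[c]=(c,0,\dots,0)$ and $\langle z\rangle=(0,\dots,0,z)$.

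\begin{defi}\label{defV}
Give $x_i$ degree $p^i$. Let $V\subset\FF_q[x_0,\dots,x_e]$ be the space of polynomials of degree at most $p^e$, and let $\ell\in V$ be the constant polynomial $1$. Witt addition is homogeneous, so $U$ acts on $V$ by translation, $(\tau_uy)(x)=y(x+u)$. Put
\[D:=\sum_{c\in\FF_q^*}c^{-1}\tau_{[c]}\in k[U].\]
\end{defi}

Let $1\leq m\leq p^e$. Define a subgroup of $U^m$ and a homomorphism $z:G\to\FF_q$ by
\[G:=\{g=(u_1,\dots,u_m)\ |\ u_1+\dots+u_m=\langle z(g)\rangle\text{ for some }z(g)\in\FF_q\}.\]
Let $\xi\in V^{\otimes m}$ be the polynomial that gives the last coordinate of the sum of $m$ Witt vectors. Adding $\langle z\rangle$ to a Witt vector adds $z$ to its last coordinate, so
\begin{equation}\label{carry}
g\xi=\xi+z(g)\,\ell^{\otimes m}\qquad\text{for all }g\in G.
\end{equation}
Let $D_i\in k[U^m]$ be $D$ acting in the $i$-th factor, and put
\[\Theta:=D_1D_2\cdots D_m\cdot D_1^{\,p^e-m}.\]

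\begin{lem}\label{theta}
Let $\eta,\eta_0$ be elements of a $k[U^m]$-module such that $g\eta=\eta+z(g)\eta_0$ for all $g\in G$. Then $\Theta\eta=-\eta_0$.
\end{lem}
\begin{proof}
The vectors fixed by the kernel of $z$ form a submodule containing $\eta$. On it the $m$ actions of $U$ coincide, so $\Theta\eta=D_1^{p^e}\eta$. The algebra $k[U]$ is commutative and $p^e[c]=\langle c^{p^e}\rangle$, so
\[D^{p^e}=\sum_{z\in\FF_q^*}z^{-1}\tau_{\langle z\rangle}.\]
Therefore $\Theta\eta=\sum_z z^{-1}(\eta+z\eta_0)=-\eta_0$, because $\sum_zz^{-1}=0$ for $q>2$.
\end{proof}

\subsection{Seeds and their tensor powers}
Let $\Xx$ be a stack with an action of $U$, and let $A$ be $A^h(\Xx)$ or $A^c(\Xx)$.

\begin{defi}\label{defseed}
Let $r\geq1$. A \textit{seed of type $(s,n,r)$} in $A$ is a $U$-equivariant $\FF_q$-linear map $\rho:V\to H^n(F_sA)$ such that the class $\kappa:=\rho(\ell)$ has the following properties.
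\begin{enumerate}
\item[(S1)] It lies in the image of $H^n(F_{s-r}A)$.
\item[(S2)] Its image in $H^n(A_{[s-r,\infty]})$ is not of the form $Dh$ with $h$ in the image of $H^n(A_{[s-r,s-1]})$.
\end{enumerate}
\end{defi}

Given a seed, put $P=A^{\otimes m}$. This is the corresponding filtered complex of $\Xx^m$, and $U^m$ acts on it. Let
\[\Xi:=\rho^{\otimes m}(\xi)\in H^{mn}(F_{ms}P),\]
and let $\theta$ be the image of $\Xi$ in $H^{mn}(\gr_{ms}P)$.

\begin{prop}\label{witness}
The class $\theta$ has a $G$-invariant $mr$-witness, but no $G$-invariant $(mr+1)$-witness.
\end{prop}
\begin{proof}
By \eqref{carry} we have $g\Xi=\Xi+z(g)\kappa^{\otimes m}$ for $g\in G$. By (S1), the class $\kappa^{\otimes m}$ comes from $F_{ms-mr}P$. So the image of $\Xi$ in $H^{mn}(P_{[ms-mr+1,ms]})$ is a $G$-invariant $mr$-witness of $\theta$.

By (S2) there is a linear form $\alpha$ on $H^n(A_{[s-r,\infty]})$ such that $\alpha(\kappa)=1$ and $\alpha D$ vanishes on the image of $H^n(A_{[s-r,s-1]})$. This image is the kernel of the map to $H^n(A_{[s,\infty]})$, so $\alpha D$ is induced by a linear form $\psi$ on the latter space. In the language of Remark \ref{dual}, we have morphisms $\alpha:A\to k^n_{(s-r)}$ and $\psi:A\to k^n_{(s)}$ with $\alpha D=\iota_r\psi$. Taking the $m$-th tensor power gives
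\[\alpha^{\otimes m}\circ D_1\cdots D_m=\iota_{mr}\circ\psi^{\otimes m}:P\lra k^{mn}_{(ms-mr)}.\]
It follows that the linear form $\alpha^{\otimes m}\Theta$ on $H^{mn}(P_{[ms-mr,\infty]})$ factors through $H^{mn}(P_{[ms,\infty]})$.

Suppose that $\Xi'\in H^{mn}(P_{[ms-mr,ms]})$ is a $G$-invariant witness of $\theta$. Then $\Xi$ and $\Xi'$ have the same image in $H^{mn}(P_{[ms,\infty]})$, so $\alpha^{\otimes m}\Theta$ takes the same value on both. But Lemma \ref{theta} gives $\Theta\Xi=-\kappa^{\otimes m}$ and $\Theta\Xi'=0$, so the two values are $-1$ and $0$.
\end{proof}

\subsection{Passing to a quotient}
An invariant witness need not descend to $[\Xx^m/G]$, because $G$ has cohomology in high degrees. We remove this obstruction by enlarging the group. Choose a finitely generated free pro-$p$ group $\Phi$ with a surjection onto the $p$-group $G$. Let $G'$ run over the finite quotients of $\Phi$ through which this surjection factors, and let $G'$ act on $\Xx^m$ through $G$.

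\begin{teo}\label{lengthen}
Suppose that $A$ has a seed of type $(s,n,r)$, and let $1\leq m\leq p^e$. For all sufficiently large $G'$, the corresponding filtered complex of $[\Xx^m/G']$ has $\delta_{mr}\neq0$ on $E_{mr}^{ms,mn}$.
\end{teo}
\begin{proof}
Put $Q=P_{[ms-mr+1,ms]}$. The colimit over $G'$ of the Hochschild--Serre spectral sequences for this subquotient has $E_2$-term $H^a(\Phi,H^b(Q))$. This vanishes for $a\geq2$, because $\Phi$ is free. Hence every element of $H^{mn}(Q)^G$ is the restriction of a class on $[\Xx^m/G']$ once $G'$ is large.

Apply this to the witness of Proposition \ref{witness}. We obtain a class $\theta'$ of level $ms$ on $[\Xx^m/G']$ that restricts to $\theta$ and has an $mr$-witness. An $(mr+1)$-witness of $\theta'$ would restrict to a $G$-invariant $(mr+1)$-witness of $\theta$, and there is none. We conclude by Lemma \ref{retract}.
\end{proof}

\section{Construction of seeds}\label{sec:seed}

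We now construct a finite flat group scheme over $W$ whose classifying stack carries a seed for each of the two filtrations. The seed is cup product with a class $w$ of degree $p-1$. Conditions (S1) and (S2) are checked by comparing the weights of a finite torus.

\subsection{Torsion of a supersingular elliptic curve}
Let $\Oo_K$ be the ring of integers of an imaginary quadratic field in which $p$ is inert. Choose an elliptic curve $\Ee$ over $W$ with an action of $\Oo_K$ (see \cite{Gro}). Its reduction is supersingular. Identify $\Oo_K/p$ with $\FF_{p^2}\subset k$ through its action on $H^1(\Ee_k,\Oo)$. It then acts on $H^0(\Ee_k,\Omega^1)$ by the conjugate character.

\begin{defi}
For a finite-dimensional $\FF_q$-vector space $L$, let
\[K(L):=\Hom_{\FF_{p^2}}(L,\Ee[p]).\]
This is a finite flat group scheme over $W$, contravariant in $L$. We write $BK(L)$ for the classifying stack of its special fibre.
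\end{defi}

Let $q=p^f$. For $0\leq j<f$ let $L^{(j)}$ be the extension of scalars of $L$ along the embedding $c\mapsto c^{p^j}$ of $\FF_q$ in $k$. We call $j$ the \textit{twist}, and we put
\[R(L):=\Lambda\Big(\bigoplus_jL^{(j)}\Big)\otimes\Sym\Big(\bigoplus_jL^{(j)}\Big),\]
with exterior generators in degree one and polynomial generators in degree two.

\begin{prop}\label{BK}
\begin{enumerate}
\item There is a natural isomorphism $H^1_\dR(BK(L))=\bigoplus_jL^{(j)}$. The Frobenius $\varphi$ is injective on $L^{(0)}$.
\item Each of $H^*_\dR(BK(L))$, $H^*(\gr A^h)$ and $H^*(\gr A^c)$ has a natural filtration with associated graded $R(L)$. A monomial with $a$ factors of even twist and $b$ factors of odd twist has level $-b$ in $A^h$ and level $a$ in $A^c$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose an $\FF_{p^2}$-basis of $L$, so that $K(L)_k=J[p]$ for a power $J$ of $\Ee_k$. Any linear map between such spaces is induced by a homomorphism of powers of $\Ee_k$, so the following computation is natural in $L$.

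Let $H$ denote de Rham or Hodge cohomology. Then $H^*(J)$ is the exterior algebra on the primitive classes
\[M=H^1(J)=L\otimes_{\FF_{p^2}}H^1(\Ee_k)=\bigoplus_jL^{(j)}.\]
The even twists make up $H^1(J,\Oo)$ and the odd twists make up $H^0(J,\Omega^1)$. In de Rham cohomology, the kernel of $\varphi$ is $H^0(J,\Omega^1)$.

We have $BK(L)=[J/J]$, where $J$ acts on itself through multiplication by $p$. The nerve $J\times J^\bullet$ of the cover $J\to[J/J]$ gives a multiplicative spectral sequence. Its $E_1$-term is the cobar complex of the coalgebra $\Lambda M$ with coefficients in $\Lambda M$. The coaction is trivial, since multiplication by $p$ is zero on $M$. Hence $E_2=\Lambda M\otimes\Sym M$, with generators in $E_2^{0,1}$ and $E_2^{1,1}$. As $E_2^{a,0}=0$ for $a>0$, the generators are permanent cycles and the spectral sequence degenerates.

This proves the statements on de Rham cohomology and on $A^h$. The statement on $A^c$ follows, because the Frobenius twist raises $j$ by one and $f$ is even.
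\end{proof}

\subsection{A cup product}
The de Rham cohomology of a stack $\Xx$ is the cohomology of the structure sheaf of its crystalline site over $k$. A class $\ell\in H^1_\dR(\Xx)$ is therefore a $\GG_a$-torsor on that site. Let
\[b(\ell)\in H^2_\dR(\Xx)\]
be the obstruction to lifting it along $0\to\GG_a\to W_2\to\GG_a\to0$, where $W_2$ is the group of Witt vectors of length two. Up to sign, this extension is given by the cocycle
\[C(a,a')=\frac{(a+a')^p-a^p-a'^p}{p}.\]
In particular $b(c\ell)=c^pb(\ell)$ for $c\in k$.

\begin{lem}\label{bock}
If $\ell\in L^{(0)}\subset H^1_\dR(BK(L))$ is non-zero, then $b(\ell)\neq0$.
\end{lem}
\begin{proof}
On $BK(L)$ and on its square we have $H^0_\dR=k$, so the map $H^1(\GG_a)\to H^1(W_2)$ is injective. Together with the K\"unneth formula for $H^1(\GG_a)$, this shows that a class in $H^1(W_2)$ on the square is determined by its restrictions to the two factors. Hence multiplication by $p$ on $K(L)$ induces multiplication by $p$ on $H^1(BK(L),W_2)$. This group is therefore killed by $p$.

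If $\ell$ lifted to a class $\hat\ell\in H^1(W_2)$, then $p\hat\ell$ would be the image of $\varphi(\ell)\in H^1(\GG_a)$. So $\varphi(\ell)=0$, contradicting Proposition \ref{BK}.
\end{proof}

The next lemma is a variant of Kraines's formula for a $p$-fold Massey power \cite{Kra}. For $p=2$ it says that $\ell^2=b(\ell)$.

\begin{lem}\label{massey}
Let $\ell,t_1,\dots,t_{p-2}\in H^1_\dR(\Xx)$ satisfy $t_i\ell=0$ for all $i$. Then there is a class $w\in H^{p-1}_\dR(\Xx)$ such that
\[\ell w=\pm\, t_1\cdots t_{p-2}\,b(\ell).\]
\end{lem}
\begin{proof}
Twisting by the torsor $\ell$ is an exact tensor functor $S\mapsto\underline S$ from finite-dimensional representations of $\GG_a$ to crystals on $\Xx$. Let $S_j$ be the polynomials in $x$ of degree at most $j$, with $\GG_a$ acting by translation. Let $\pi:S_{p-2}\to k$ be the coefficient of $x^{p-2}$.

The extension $0\to k\to S_1\to k\to0$ has cocycle $\epsilon(a)=a$, whose class maps to $\ell$. Since $t_i\ell=0$, the class $t_i$ lifts to $H^1(\underline S_1)$. Multiplying these lifts gives $\hat t\in H^{p-2}(\underline S_{p-2})$ with $\pi\hat t=t_1\cdots t_{p-2}$.

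Let $\zeta\in\Ext^1_{\GG_a}(S_{p-2},k)$ be the class of
\[0\lra k\lra S_{p-1}\xrightarrow{\ d/dx\ }S_{p-2}\lra0,\]
which has cocycle $\zeta(a)(y)=\int_0^ay\,dx$. Put $w=\zeta\hat t$. It suffices to show that $\epsilon\zeta=-C\pi$ in $\Ext^2_{\GG_a}(S_{p-2},k)$.

Over $\mathbb Q$, consider the cochain $\eta(a)(y)=\int_0^a(a-x)y\,dx$. Splitting the integral over $[0,a+a']$ at $a'$ gives
\[\eta(a+a')(y)=\eta(a')(y)+\eta(a)\big(y(x+a')\big)+a\int_0^{a'}y\,dx.\]
This says that $\partial\eta=-\epsilon\zeta$. Since $\eta(a)(x^j)=a^{j+2}/((j+1)(j+2))$, we can write
\[\eta(a)=\eta_0(a)+\frac{a^p}{p(p-1)}\,\pi\]
with $\eta_0$ integral at $p$. Then $\partial\eta_0=-\epsilon\zeta+C\pi/(p-1)$, and reduction modulo $p$ gives the claim.
\end{proof}

\subsection{The stack}
Let $V$ and $\ell$ be as in Definition \ref{defV}, and put
\[V^+:=V\oplus\FF_qv_1\oplus\dots\oplus\FF_qv_{p-2}.\]
The group $\Gamma:=\FF_q^{\,p-2}$ acts on $V^+$: the element $(a_i)$ fixes $V$ and sends $v_i$ to $v_i+a_i\ell$. When $p=2$ there are no $v_i$ and $\Gamma$ is trivial. Define
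\[\GG:=K(V^+)\rtimes\Gamma,\qquad \Xx:=B\GG_k.\]
Let $U$ act on $V^+$ by fixing the $v_i$. This action commutes with $\Gamma$, so $U$ acts on $\GG$ and on $\Xx$.

Restriction to $V$ is a homomorphism $\GG\to K(V)$. By Proposition \ref{BK} it gives a $U$-equivariant map
\[V\lra V^{(0)}\lra H^1_\dR(\Xx),\]
and we use the same letter for an element of $V$ and for its image. Let $t_i\in H^1(\Gamma,k)$ be the homomorphism $(a_j)\mapsto a_i$, also regarded as a class in $H^1_\dR(\Xx)$.

\begin{lem}\label{classw}
There is a $U$-invariant class $w\in H^{p-1}_\dR(\Xx)$ with $\ell w=\pm\,t_1\cdots t_{p-2}\,b(\ell)$.
\end{lem}
\begin{proof}
Let $V_0\subset V^+$ be the span of $\ell$ and the $v_i$, and let $\Xx_0$ be the classifying stack of $K(V_0)_k\rtimes\Gamma$. The map $\Xx\to\Xx_0$ is $U$-invariant, and $\ell$ and the $t_i$ come from $\Xx_0$. By Lemma \ref{massey} it suffices to show that $t_i\ell=0$ on $\Xx_0$.

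In the Hochschild--Serre spectral sequence for $\Gamma$, the product $t_i\ell$ is represented in $E_2^{1,1}$ by the cocycle $(a_j)\mapsto a_i\ell$. This is the coboundary of $v_i$. So $t_i\ell$ is pulled back from $B\Gamma$. It is zero because $\ell$ restricts to zero along the section $B\Gamma\to\Xx_0$.
\end{proof}

\subsection{Weights}
Let $T=(\FF_q^*)^p$, and denote its $p$ coordinate characters by $\lambda,\nu,\mu_1,\dots,\mu_{p-2}$. We write characters additively, with coefficients modulo $q-1$. Let $T$ act on $V^+$ by giving $v_i$ weight $\mu_i$ and giving a homogeneous polynomial $y\in V$ weight $\lambda+\deg(y)\nu$.

This action normalizes $\Gamma$, so $T$ acts on $\Xx$, and $t_i$ has weight $\mu_i-\lambda$. It also normalizes $U$: conjugation by $g\in T$ sends $\tau_{[c]}$ to $\tau_{[c/\nu(g)]}$. Hence
\begin{equation}\label{lower}
D\text{ sends vectors of weight }\omega+\nu\text{ to vectors of weight }\omega.
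\end{equation}
The order of $T$ is prime to $p$, so taking weight spaces is exact.

Consider the algebra $H^*(\Gamma,k)\otimes R(V^+)$. Let $y$ run over the monomial basis of $V$. The algebra has exterior generators of degree one, with the following weights, for $0\leq j<f$:
\[y^{(j)}:\ p^j(\lambda+\deg(y)\nu),\qquad v_i^{(j)}:\ p^j\mu_i,\qquad t_i^{(j)}:\ p^j(\mu_i-\lambda).\]
Each has a polynomial companion of degree two and the same weight. The generators of $H^*(\Gamma,k)$ have level zero in both filtrations.

Since $\Gamma$ is a normal $p$-subgroup of $\Gamma\rtimes T$, any representation of the latter has a filtration with $\Gamma$-trivial quotients. By Proposition \ref{BK} and Hochschild--Serre, we deduce the following for $A=A^h(\Xx)$ or $A^c(\Xx)$. If a weight occurs in $H^n(A_{[a,b]})$, then it is the weight of a monomial of degree $n$ whose level lies in $[a,b]$. Put
\[\chi:=2\lambda+\mu_1+\dots+\mu_{p-2}.\]

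\begin{lem}\label{weights}
A non-zero monomial of degree at most $p$ and of weight $\chi+c\nu$ has one of the following forms.
\begin{enumerate}
\item[(I)] $y^{(0)}y'^{(0)}v_1^{(0)}\cdots v_{p-2}^{(0)}$. This has degree $p$, level $0$ in $A^h$ and level $p$ in $A^c$.
\item[(II)] $y^{(1)}t_1^{(0)}\cdots t_{p-2}^{(0)}$, with at most one factor replaced by its companion. This has level $-1$ in $A^h$ and level $0$ in $A^c$.
\end{enumerate}
In case \textup{(II)} we have $c\not\equiv1\pmod{q-1}$.
\end{lem}
\begin{proof}
Fix $i$, so that $p\geq3$. Let $n_i$ be the number of factors whose weight involves $\mu_i$. The coefficient of $\mu_i$ is a sum of $n_i$ powers of $p$ and is congruent to $1$ modulo $q-1$. So $n_i\equiv1\pmod{p-1}$, and $n_i$ is $1$ or $p$.

Suppose that $n_i=p$. Then all factors are exterior, so each twist occurs at most twice. The sum of powers is then an integer between $p$ and $q-1$, which is not congruent to $1$. Hence $n_i=1$, and the factor in question has twist zero.

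Let $a$ be the number of indices $i$ for which this factor is $t_i^{(0)}$ or its companion. At most two factors remain, and they come from $V$. Comparing coefficients of $\lambda$, their twists satisfy
\[\textstyle\sum p^j\equiv2+a\pmod{q-1}.\]
The left side lies between $0$ and $q$, and $2\leq2+a\leq p<q-1$. So the congruence is an equality. Either there are two factors of twist zero and $a=0$, or there is one factor of twist one and $a=p-2$. These are cases (I) and (II).

In case (II) we have $c\equiv p\deg(y)$. This is a multiple of $p$ between $0$ and $p^{e+1}<q-1$, so it is not congruent to $1$.
\end{proof}

\begin{teo}\label{seed}
The map $\rho:V\to H^p_\dR(\Xx)$ given by $\rho(y)=yw$ is a seed of type $(p,p,p)$ in $A^c(\Xx)$ and a seed of type $(0,p,1)$ in $A^h(\Xx)$.
\end{teo}
\begin{proof}
In both cases $H^p(F_sA)=H^p_\dR(\Xx)$. By Lemma \ref{classw}, the map $\rho$ is $U$-equivariant and
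\[\kappa=\pm\,t\,b(\ell),\qquad\text{where }t=t_1\cdots t_{p-2}.\]
The class $b(\ell)$ has weight $p\lambda$, so $\kappa$ has weight $\chi$.

We first check (S1). The class $b(\ell)$ comes from $BK(\FF_q\ell)$. For $j\neq j'$ we have $p<p^j+p^{j'}\leq q-1$. So the only monomial of degree two and weight $p\lambda$ in $R(\FF_q\ell)$ is the companion of $\ell^{(1)}$. By Proposition \ref{BK}, the class $b(\ell)$ therefore comes from $F_0A^c$ and from $F_{-1}A^h$. The classes $t_i$ come from $F_0$ in both filtrations, and (S1) follows.

Next we show that $\kappa\neq0$. Write $H^b=H^b_\dR(BK(V^+))$. By Lemma \ref{bock}, the class $b(\ell)$ spans a $\Gamma$-invariant line $N\subset H^2$. In the Hochschild--Serre spectral sequence for $\Gamma$, the class $\kappa$ is represented up to sign by the image of the non-zero element $t\otimes b(\ell)$ under
\[H^{p-2}(\Gamma,N)\lra H^{p-2}(\Gamma,H^2)=E_2^{p-2,2}.\]
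The kernel of this map is a quotient of $H^{p-3}(\Gamma,H^2/N)$. The differentials into $E^{p-2,2}$ start from subquotients of $H^a(\Gamma,H^{p-1-a})$ with $a<p-2$. Every weight in these groups is that of a monomial of degree $p-1$ whose part in $H^*(\Gamma,k)$ has degree less than $p-2$. By Lemma \ref{weights}, no such monomial has weight $\chi$. Hence $\kappa\neq0$.

Finally we check (S2). By Lemma \ref{weights}, the weight $\chi$ does not occur in $H^p(F_{s-r-1}A)$. So $\kappa$ remains non-zero in $H^p(A_{[s-r,\infty]})$. Suppose that it equals $Dh$ with $h$ in the image of $H^p(A_{[s-r,s-1]})$. By \eqref{lower} we may assume that $h$ has weight $\chi+\nu$. By Lemma \ref{weights}, every monomial of degree $p$ with this weight has the form (I), and so has level $s$. Thus $h=0$, a contradiction.
\end{proof}

\section{Differentials on liftable varieties}\label{sec:main}

We combine the two previous sections to obtain one basic variety for each $m$. The remaining cases follow from duality and from products with elliptic curves.

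\subsection{The basic examples}

\begin{teo}\label{basic}
For every $m\geq1$ there is a liftable variety $Y_m$ of dimension $mp+1$ with both of the following properties.
\begin{enumerate}
\item The conjugate differential $d_{mp+1}$ from the spot $(mp,0)$ to the spot $(0,mp+1)$ is non-zero.
\item The Hodge-to-de Rham differential $d_m$ from the spot $(0,mp)$ to the spot $(m,mp-m+1)$ is non-zero.
\end{enumerate}
\end{teo}
\begin{proof}
Choose $e$ with $p^e\geq m$, and let $\GG$ and $\Xx$ be as in Section \ref{sec:seed}. By Theorems \ref{seed} and \ref{lengthen}, there is a finite group $G'$ such that $[\Xx^m/G']$ has $\delta_{mp}\neq0$ on $E_{mp}^{mp,mp}$ for $A^c$, and $\delta_m\neq0$ on $E_m^{0,mp}$ for $A^h$. This stack classifies the special fibre of $\GG^m\rtimes G'$, which is a finite flat group scheme over $W$. Apply Corollary \ref{transfer} with $n=mp$.
\end{proof}

\subsection{The two spectral sequences}
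Let $J$ be a product of $g$ elliptic curves. It is liftable and both its spectral sequences degenerate. So for $0\leq a,b\leq g$, the complex $k^{a+b}_{(a)}$ is a retract of $A^c(J)$ and $k^{a+b}_{(-a)}$ is a retract of $A^h(J)$. Lemma \ref{retract} and the K\"unneth formula then give the following, for either spectral sequence.
\begin{equation}\label{translate}
\text{If $d_r\neq0$ at $(i,j)$ on $Y$, then $d_r\neq0$ at $(i+a,j+b)$ on $Y\times J$.}
\end{equation}

\begin{teo}\label{conjugate}
Let $n\geq1$, $r\geq2$ and $i,j\geq0$. The following are equivalent.
\begin{enumerate}
\item There is a liftable variety of dimension $n$ whose conjugate differential $d_r$ is non-zero at the spot $(i,j)$.
\item We have $r\equiv1\pmod p$, $\ r-1\leq i\leq n$ and $j\leq n-r$.
\end{enumerate}
\end{teo}
\begin{proof}
Assume (1). The congruence follows from Theorem \ref{drinfeld}. The inequalities say that the source and the target of $d_r$ lie in $[0,n]^2$.

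Assume (2) and write $r=mp+1$. On the $r$-dimensional variety $Y_m$, the differential $d_r$ from $(r-1,0)$ to $(0,r)$ is non-zero. The conjugate spectral sequence is multiplicative, and its top class survives because $H^{2r}_\dR(Y_m)\neq0$. By the Leibniz rule, Serre duality therefore induces a perfect pairing on every page, for which the differential is self-adjoint up to sign. So $d_r$ is also non-zero from $(r,0)$ to $(1,r)$.

Now apply \eqref{translate} to these two differentials, with $g=n-r$. The resulting sources are all the spots with $r-1\leq i\leq n$ and $0\leq j\leq n-r$.
\end{proof}

\begin{cor}
The conjugate spectral sequence of every liftable $n$-fold degenerates at page $p\lfloor(n-1)/p\rfloor+2$. For every $n>p$ there is a liftable $n$-fold for which it degenerates at no earlier page.\qed
\end{cor}

\begin{teo}\label{hodge}
Let $r\geq1$, $i\geq0$ and $j\geq rp$. There is a liftable variety whose Hodge-to-de Rham differential $d_r$ is non-zero at the spot $(i,j)$. For $(i,j)=(0,rp)$ it can be taken of dimension $rp+1$.
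\end{teo}
\begin{proof}
Apply \eqref{translate} to the variety $Y_r$ of Theorem \ref{basic}.
\end{proof}

\begin{rmk}
Unlike Theorem \ref{conjugate}, Theorem \ref{hodge} does not list all the possible spots. By \cite{DI}, a Hodge-to-de Rham differential on a liftable variety vanishes when $i+j<p$, and it vanishes trivially when $j<r-1$. We do not know which of the remaining spots with $j<rp$ occur.
\end{rmk}

\end{document}
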